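\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vm}{v_{\rm M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\partial}

\title[Shock waves from the Boltzmann equation]{Shock Waves in the Nonlinear Acoustic Limit of the Relativistic Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive entropy solutions of the inviscid Burgers equation from the relativistic Boltzmann equation in one space dimension, through the formation of shocks and all their later interactions. The gas is a perturbation of amplitude $\delta$ of a J\"uttner equilibrium. The Knudsen number $\eps$ satisfies $\delta^2\ll\eps\ll\delta$, so the Reynolds number tends to infinity. The acoustic profiles are arbitrary functions in $L^2\cap L^\infty$, and the convergence is strong in $L^2$ and uniform over all $t\ge0$. In the limit, Boltzmann's entropy decreases by exactly the amount dissipated in the shocks. We treat hard cross-sections with angular cutoff, and also Newtonian hard spheres. The proof rests on a space-time $L^2$ estimate for products of waves with different speeds, which yields every convex entropy inequality for each sound wave separately.
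\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

A dilute gas of relativistic particles whose state depends on one space variable obeys the Boltzmann equation
\begin{equation}\label{BE}
\p_tf+\hat v_1\p_xf=\frac1\eps Q(f,f),\qquad t\ge0,\quad x\in\R,\quad v\in\R^3 .
\end{equation}
Here $\eps$ is the Knudsen number. In units where the rest mass and the speed of light are $1$, a particle of momentum $v$ has energy $v^0=\sqrt{1+|v|^2}$ and velocity $\hat v=v/v^0$. The collision operator is
\[
Q(f,k)(v)=\int_{\R^3}\int_{\mathbb S^2}\vm\,\sigma(g,\theta)\,[f(v')k(v_*')-f(v)k(v_*)]\,d\omega\,dv_* ,
\]
where the relative momentum $g$ and the M\o ller velocity $\vm$ are
\[
g=g(v,v_*)=\sqrt{2(v^0v_*^0-v\cdot v_*-1)},\qquad \vm=\frac{g\sqrt{g^2+4}}{2v^0v^0_*}.
\]
They satisfy $g\le|v-v_*|$, $g\le2\sqrt{v^0v_*^0}$ and $\vm\le2$. In the center-of-momentum frame the outgoing momenta $v',v'_*$ are $\pm\frac g2\omega$, and $\theta$ is the angle between $v$ and $v'$. Collisions preserve $v+v_*$, $v^0+v_*^0$ and $g$. The measure
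\[
d\Lambda=\vm\,\sigma\,d\omega\,dv_*\,dv
\]
is invariant under $(v,v_*)\leftrightarrow(v',v_*')$ and under $(v,v')\leftrightarrow(v_*,v'_*)$.

We fix any temperature $\Theta>0$ and let $J(v)$ be the probability density proportional to $e^{-v^0/\Theta}$. The entropy relative to this J\"uttner equilibrium is
\[
H(f|J)=\iint\Big(f\log\frac fJ-f+J\Big)dv\,dx .
\]

As $\eps\to0$, solutions of \eqref{BE} are expected to approach an inviscid compressible flow. Such flows develop shocks, after which an entropy condition is needed to select the solution. A basic question of kinetic theory is whether the Boltzmann equation makes this selection for general data. We answer it for sound waves of small amplitude.

\subsection{Previous results on the relativistic equation and on fluid limits}
The spatially homogeneous relativistic equation was studied by Strain and Yun \cite{SY}. Jang and Yun \cite{JY} proved the propagation of its $L^p$ bounds, and $L^\infty$ bounds are in \cite{JSY}. For the inhomogeneous equation near equilibrium see \cite{DE,GS,Wang}. Large Newtonian data in one space dimension are studied in \cite{BCP,Wynter,Zhu}.

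The compressible Euler limit for smooth flows was proved by Caflisch \cite{Caf} and, in the relativistic case, by Speck and Strain \cite{SS}. The linear acoustic limit \cite{BGL} and the incompressible Navier--Stokes limit \cite{GSR,LZ} are global in time, but they do not involve shock formation.

Kinetic shock profiles go back to \cite{CN}. Yu \cite{Yu} justified the Euler limit for piecewise smooth flows with non-interacting weak shocks, and Huang, Wang, Wang and Yang \cite{HWWY} did so for Riemann solutions. In these works the shocks are present from the start, and their pattern is built into an approximate solution. Limits to general small $BV$ solutions are known for viscous fluid models \cite{BB,CKV}.

Two further theories are close to ours. DiPerna and Majda \cite{DM} showed that small $BV$ solutions of hyperbolic systems are described to leading order by inviscid Burgers equations. The theory of diffusion waves \cite{Kaw,LY} describes the large-time behavior of dissipative systems, including the Boltzmann equation, by viscous Burgers and heat equations. It assumes that the perturbation is small in $L^1$ on the scale of the mean free path, which means a small Reynolds number.

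\subsection{Hypothesis on the collision cross-section}
We assume that
\begin{equation}\label{cross}
\sigma(g,\theta)=g^\kappa\sigma_0(\theta),\qquad\kappa\ge0,
\end{equation}
where $\sigma_0$ is bounded and nonnegative, and $\sigma_0(\theta)+\sigma_0(\pi-\theta)>0$ almost everywhere. This covers constant cross-sections and the cross-section $g\sin\theta$ of \cite{JY}. Averaging $\sigma_0(\theta)$ with $\sigma_0(\pi-\theta)$ does not change $Q(f,f)$, so we take the two to be equal. Then $d\Lambda$ is also invariant under $v'\leftrightarrow v'_*$.

\subsection{Spaces}
We write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the inner product and norm of $\cH=L^2(\R^3_v)$. With $\nu=(v^0)^{\kappa/2}$, the spaces $\cH_\pm$ have norms $|k|_\pm=|\nu^{\pm1/2}k|$. The $L^2(\R_x)$ norms of $|k|$ and $|k|_\pm$ are $\|k\|$ and $\|k\|_\pm$, and $\|k\|_{H^j}^2=\sum_{i\le j}\|\p_x^ik\|^2$. For a time interval $I$ we put
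\[
\mathcal X(I)=C(I;H^2_x\cH)\cap L^2(I;H^2_x\cH_+).
\]
The quadratic and linearized collision operators are
\[
\Gamma(k,l)=\frac{Q(\sqrt Jk,\sqrt Jl)+Q(\sqrt Jl,\sqrt Jk)}{2\sqrt J},\qquad Lk=-2\Gamma(\sqrt J,k).
\]
The gain part of $\Gamma$ is denoted by $\Gamma^+$.

Let $P$ be the orthogonal projection onto $N=\sqrt J\operatorname{span}\{1,v_1,v_2,v_3,v^0\}$, let $P^\perp=1-P$, and let $V$ be multiplication by $\hat v_1$. By Lemma \ref{sound} below, the operator $A=PV|_N$ has a three-dimensional kernel and two simple eigenvalues $\pm c_s$. Here $c_s$ is the speed of sound. The unit eigenvectors $\chi_\pm=\sqrt J\phi_\pm$ are given in \eqref{phi}. With $P_0$ the orthogonal projection onto $\ker A$, we set
\begin{equation}\label{coef}
\beta=\int(\hat v_1-c_s)\phi_+^3J\,dv,\qquad D_0=P_0VL^{-1}VP_0 .
\end{equation}
We will show that $\beta>0$ and that $D_0$ is positive definite on $\ker A$.

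\subsection{Main results}
We consider a sequence of parameters $(\eps,\delta)\to(0,0)$ such that
\begin{equation}\label{regime}
\delta^2/\eps\to0,\qquad \eps/\delta\to0 .
\end{equation}
An example is $\eps=\delta^r$ with $1<r<2$.

\begin{theorem}\label{main}
Assume \eqref{cross} and \eqref{regime}. Let $\Phi_0\in L^2(\R\times\R^3)$ satisfy $\la\Phi_0,\chi_\pm\ra\in L^\infty(\R)$. Let $f_0^\eps=J+\delta\sqrt J\,\Phi_0^\eps\ge0$, where
\begin{equation}\label{data}
\|\Phi_0^\eps-\Phi_0\|+\eps\|\p_x\Phi_0^\eps\|+\eps^2\|\p_x^2\Phi_0^\eps\|\to0 .
\end{equation}
Then, for small $\eps$, equation \eqref{BE} has a unique global solution $f^\eps=J+\delta\sqrt J\,\Phi^\eps$ with datum $f_0^\eps$ such that $\Phi^\eps\in\mathcal X([0,T])$ for every $T$. This solution is nonnegative.

Let $u_\pm(\tau,y)$ be the entropy solutions of
\begin{equation}\label{burgers}
\p_\tau u_\pm\pm\frac\beta2\,\p_y(u_\pm^2)=0,\qquad u_\pm(0)=\la\Phi_0,\chi_\pm\ra .
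\end{equation}
Then
\begin{equation}\label{conv}
\sup_{t\ge0}\Big\|\Phi^\eps(t)-\sum_\pm u_\pm(\delta t,x\mp c_st)\,\chi_\pm-e^{\eps tD_0\p_x^2}P_0\Phi_0-e^{-tL/\eps}P^\perp\Phi_0\Big\|\to0 .
\end{equation}
\end{theorem}

The last two terms in \eqref{conv} are the heat and shear modes, which stay frozen for $t\ll1/\eps$, and the initial layer. Condition \eqref{data} places no restriction on $\Phi_0$. Indeed, one may truncate $\Phi_0$ at $\pm\sqrt J/\delta$ and mollify in $x$ at scale $\sqrt\eps$.

\begin{corollary}\label{entropy}
In the setting of Theorem \ref{main}, for every $\tau>0$,
\[
\delta^{-2}H\big(f^\eps(\tau/\delta)\,|\,J\big)\to\tfrac12\big(\|u_+(\tau)\|^2+\|u_-(\tau)\|^2+\|P_0\Phi_0\|^2\big).
\]
\end{corollary}

For smooth data the right side is constant until the first shock appears. For piecewise smooth $u_\pm$ it then decreases at the rate $\frac\beta{12}\sum|\text{jump}|^3$. Thus the entropy production survives the inviscid limit, at a rate that does not depend on the cross-section.

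\begin{theorem}\label{newton}
Theorem \ref{main} and Corollary \ref{entropy} also hold for the Newtonian hard-sphere equation $\p_tf+v_1\p_xf=\eps^{-1}Q(f,f)$. In that case $J$ is the standard Gaussian, $V=v_1$, $\nu=1+|v|$, the function $|v|^2$ replaces $v^0$ in $N$, and
\[
c_s=\sqrt{5/3},\qquad\phi_\pm=\sqrt{3/10}\,\big(|v|^2/3\pm c_sv_1\big),\qquad\beta=2\sqrt2/3 .
\]
\end{theorem}

To our knowledge, these are the first results that follow solutions of a Boltzmann equation through the formation and merging of shocks for general profiles. Nothing is assumed about the number or position of the shocks, and the profiles may have infinite variation. The limit is the weakly nonlinear form of the Euler equations from \cite{DM}. We do not prove the Euler limit at fixed amplitude, which would require removing the condition $\delta^2\ll\eps$. Nor do we treat periodic data, for which different waves can resonate \cite{MR}.

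We now describe the proof. On the scale of the mean free path, the perturbation has $L^2$ norm of order $\zeta=\delta/\sqrt\eps\to0$. Its $L^1$ norm is at best of the order of the Reynolds number $\delta/\eps\to\infty$. So the decay estimates behind diffusion waves are not available, and we work in $L^2$ only.

The main difficulty is that the $H$-theorem gives one inequality for five waves together. To identify the limit we use all convex entropy inequalities for each sound wave alone. In these inequalities the other waves appear through terms such as $w_jw_k\p_xw_l$, where $w_j$ and $w_k$ have different speeds. Estimated directly up to the time of shock formation, such terms are at least $\sqrt{\delta/\eps}$ times too large. We prove instead that
\[
\|w_jw_k\|_{L^2((0,\infty)\times\R)}\le C\zeta^2 .
\]
This makes their relative size $O(\zeta)$ for all time. The effective viscosity also couples the waves, and we remove that coupling by a linear change of unknown.

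Several tools are borrowed. The decomposition around a local equilibrium is that of Liu, Yang and Yu \cite{LYY}, and the compensating functional is due to Shizuta and Kawashima \cite{SK}. The functional in Lemma \ref{inter} is of the type introduced by Glimm \cite{Glimm} and Bony \cite{Bony}. Ifrim and Tataru \cite{IT} combined such a functional with an $L^6$ bound for small $L^2$ solutions of dispersive equations. The limit is identified by DiPerna's uniqueness theorem \cite{DiP}.

\subsection{Outline of the paper}
Section \ref{prelim} collects the properties of the collision operator and of the Burgers equation that we need. Section \ref{energy} contains the energy estimates. In Section \ref{waves} we reduce the kinetic equation to five viscous waves and bound their interactions. The main results are proved in Section \ref{limit}.

\section{Preliminary lemmas}\label{prelim}

Constants $c,C>0$ depend only on $\sigma$ and $\Theta$ unless stated otherwise. We use the identity
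\begin{equation}\label{pyth}
g(v,v')=g(v_*,v'_*)=g\sin(\theta/2)
\end{equation}
from \cite[Proposition 2.7]{JY}. It gives a substitute for the change of variables $v_*\mapsto v'$.

\begin{lemma}\label{jac}
For $v\in\R^3$, $0<\theta_0<\pi$ and $\psi\ge0$,
\[
\iint_{\theta\ge\theta_0}\vm\,\psi(v')\,d\omega\,dv_*\le\frac{8\pi}{\sin^6(\theta_0/2)}\int_{\R^3}\psi(v')\,dv' .
\]
\end{lemma}

\begin{proof}
Let $(E,\Omega)$ and $(E',\Omega')$ be the energy and direction of $v_*$ and of $v'$ in the rest frame of $v$. Since $dv_*/v_*^0$ is Lorentz invariant,
\[
\vm\,dv_*=(v^0)^{-1}(E^2-1)\,dE\,d\Omega .
\]
Fix $\theta$ and put $\ell=\sin^2(\theta/2)$. By \eqref{pyth}, $E'-1=\ell(E-1)$. Hence $(E^2-1)\,dE\le\ell^{-3}(E'^2-1)\,dE'$. If $\Omega$ and the azimuth of $\omega$ are uniformly distributed, so is $\Omega'$, by rotation invariance. For fixed $\theta$, the integral in $v_*$, averaged over the azimuth, is therefore at most $\ell^{-3}\int\vm(v,v')\psi(v')\,dv'$. Now integrate in $\theta$ and use $\vm\le2$.
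\end{proof}

For standard cross-sections the next lemma is in \cite{DE,GS}. We include a proof that covers \eqref{cross} at every temperature.

\begin{lemma}\label{gap}
The function $\nu_J=\iint\vm\sigma J_*\,d\omega\,dv_*$ satisfies $c\nu\le\nu_J\le C\nu$. The operator $L:\cH_+\to\cH_-$ is bounded and symmetric, its kernel is $N$, and
\begin{equation}\label{coercive}
\la Lk,k\ra\ge c|P^\perp k|_+^2 .
\end{equation}
Moreover, $\la\Gamma^+(k,\sqrt J),k\ra\le\rho|k|_+^2+C_\rho|k|^2$ for every $\rho>0$.
\end{lemma}

\begin{proof}
We have $\vm\sigma\le C\nu\nu_*$, so $\nu_J\le C\nu$. For $|v_*|\le1$ and large $v$ we have $g^2\ge cv^0$ and $\vm\ge c$. Since $\nu_J$ is continuous and positive, $\nu_J\ge c\nu$.

Write $k=\sqrt J\phi$ and $l=\sqrt J\psi$. The symmetries of $d\Lambda$ give
\begin{align*}
\la Lk,l\ra&=\frac14\int JJ_*(\phi+\phi_*-\phi'-\phi'_*)(\psi+\psi_*-\psi'-\psi'_*)\,d\Lambda\\
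&=\la\nu_Jk,l\ra+\int JJ_*\phi\psi_*\,d\Lambda-2\int JJ_*\phi\psi'\,d\Lambda .
\end{align*}
The middle term is a Hilbert--Schmidt form on $\cH$. The last integral is $\la\Gamma^+(k,\sqrt J),l\ra$. The part of it coming from a set $\mathcal A$ of collisions is bounded by
\[
\Big(\int_{\mathcal A}J_*k^2\,d\Lambda\Big)^{1/2}\Big(\int_{\mathcal A}J'_*\,l'^2\,d\Lambda\Big)^{1/2}.
\]
This is at most $C|k|_+|l|_+$. It is $o(1)|k|_+|l|_+$ for each of the sets $\{|v_*|\ge R\}$, $\{|v_*'|\ge R\}$ and $\{\theta\le\theta_0\}$, as $R\to\infty$ and $\theta_0\to0$.

Outside these three sets, \eqref{pyth} gives $g\le2R/\sin(\theta_0/2)$. Since $1+g^2/2\ge v^0/(2v_*^0)$, all four momenta are then bounded. By Lemma \ref{jac}, this part of the form has a bounded, compactly supported kernel. This proves the last assertion. It also shows that $L-\nu_J$ is compact from $\cH_+$ to $\cH_-$.

Finally, $L\ge0$, and $Lk=0$ exactly when $\phi+\phi_*=\phi'+\phi'_*$ almost everywhere. Such a $\phi$ is a linear combination of $1$, $v$ and $v^0$ \cite{CK}. Inequality \eqref{coercive} follows from the Fredholm alternative.
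\end{proof}

\begin{lemma}\label{tri}
We have $P\Gamma=0$ and
\[
|\Gamma(k,l)|_-+|\Gamma^+(k,l)|_-\le C\big(|k|\,|l|_++|k|_+|l|\big).
\]
\end{lemma}

\begin{proof}
The first claim expresses the conservation laws. Write $d\Lambda=g^\kappa d\Lambda_0$. Then $g^\kappa\sqrt{J'_*}\le C\nu'(J'_*)^{1/4}$ and $\nu'\le C(\nu+\nu_*)$. For a test function $n$, it follows that
\begin{align*}
|\la\Gamma^+(k,l),n\ra|&\le\int\sqrt{J'_*}\,|k\,l_*n'|\,d\Lambda\\
&\le C\Big(\int(\nu+\nu_*)k^2l_*^2\,d\Lambda_0\Big)^{1/2}\Big(\int\nu'\sqrt{J'_*}\,n'^2\,d\Lambda_0\Big)^{1/2}.
\end{align*}
This is at most $C(|k|\,|l|_++|k|_+|l|)|n|_+$. The loss terms have the form $\int\sqrt{J_*}\,k\,l_*n\,d\Lambda$, which is at most $C|k|_+|l|\,|n|_+$.
\end{proof}

\begin{lemma}\label{equil}
Near $0\in N$ there are smooth maps $m:N\to N^\perp\cap\cH_+$ and $\eta,q:N\to\R$ such that
\[
Lm(u)=\Gamma(u+m(u),u+m(u)),\qquad m(u)=\tfrac12P^\perp\big(u^2/\sqrt J\big)+O(|u|^3),
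\]
and
\[
\eta(u)=\tfrac12|u|^2+O(|u|^3),\qquad dq=\big\la\nabla\eta,\,d\big[PV(u+m(u))\big]\big\ra .
\]
\end{lemma}

\begin{proof}
For small $\psi\in\operatorname{span}\{1,v,v^0\}$, the function $M=Je^\psi$ satisfies $Q(M,M)=0$. The map $\psi\mapsto\sqrt J(e^\psi-1)$ is smooth into $\cH_+$. Its projection $u$ onto $N$ is a local coordinate, and we let $m(u)$ be its projection onto $N^\perp$. This gives the first two properties.

Let $\eta=\int(M\psi-M+J)\,dv$ and $q=\int\hat v_1(M\psi-M+J)\,dv$. Then $d\eta=\int\psi\,dM\,dv$, so $\nabla\eta=\sqrt J\psi=u+O(|u|^2)$. Likewise $dq=\int\hat v_1\psi\,dM\,dv$, which is the last identity.
\end{proof}

We next describe the sound waves. Write $\E\psi=\int\psi J\,dv$ and put
\[
X=\frac{v^0-\E v^0}{\Theta},\qquad z=\frac1{\E X^2},\qquad\gamma=1+z,\qquad c_s^2=\frac{\gamma\Theta^2}{\E v_1^2},
\]
\begin{equation}\label{phi}
\phi_\pm=\frac{\varpi\pm\xi}{\sqrt{2\gamma}},\qquad\text{where}\quad\varpi=1+zX,\quad\xi=\frac{c_sv_1}{\Theta}.
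\end{equation}
The inequality $\beta>0$ below expresses the genuine nonlinearity of the relativistic gas, for which see also \cite{RXZ}.

\begin{lemma}\label{sound}
The functions $\chi_\pm=\sqrt J\phi_\pm$ are unit vectors and $A\chi_\pm=\pm c_s\chi_\pm$. The kernel of $A$ has dimension three and consists of functions even in $v_1$. Moreover $\beta>0$.
\end{lemma}

\begin{proof}
We use repeatedly the identity $\E[\hat v_1\psi]=\Theta\,\E[\p_{v_1}\psi]$. It gives $\E[\hat v_1\xi]=\E[\hat v_1\xi X]=c_s$. Also $\E\xi^2=\E\varpi^2=\gamma$.

The operator $A$ exchanges the functions even in $v_1$ with the odd ones, and the latter are the multiples of $\sqrt J\xi$. It follows that $A(\sqrt J\xi)=c_s\sqrt J\varpi$ and $A(\sqrt J\varpi)=c_s\sqrt J\xi$, and that $A$ has rank two. This proves the first two assertions. Since $\varpi$ is radial,
\[
c_s\gamma=\E[\hat v_1\xi\varpi]\le(\E\xi^2)^{1/2}(\E[\hat v_1^2\varpi^2])^{1/2}\le\gamma/\sqrt3 .
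\]

Further integrations by parts give
\begin{gather*}
\E[\hat v_1(\varpi+\xi)^3]=3\,\E[(\varpi+\xi)^2(z\hat v_1+c_s)]=6c_s\gamma^2,\\
\E[v_1^2X]=\Theta\,\E[\p_{v_1}(v_1v^0X)]=\Theta^2(1+1/z)+\E v_1^2 .
\end{gather*}
The second identity yields $\E[\xi^2\varpi]=\gamma^2+\gamma c_s^2$. Also $\E\varpi^3=1+3z+z^3\E X^3$. Using $3c_s^2\le1$, we obtain
\begin{equation}\label{betalow}
\frac{(2\gamma)^{3/2}\beta}{c_s}=3\gamma^2-3\gamma c_s^2-1-3z-z^3\E X^3\ge1+2z+3z^2-z^3\E X^3 .
\end{equation}

Let $Y=(v^0-1)/\Theta$ and $a=1/\Theta$. The density of $Y$ is proportional to $(Y+a)\sqrt{Y(Y+2a)}\,e^{-Y}$. Therefore
\[
\E[(Y-k(Y))\psi(Y)]=\E[Y\psi'(Y)],\qquad k(Y)=\frac32+\frac Y{Y+a}+\frac Y{2(Y+2a)} .
\]
The function $k$ is increasing, with values in $[\frac32,3]$. Taking $\psi=1,X,X^2$ in turn gives
\[
\E Y=\E k,\qquad\frac1z=\E k+\E[kX]\ge\frac32,\qquad\E X^3=\frac2z+\E[(k-\E k)X^2]\le\frac7{2z}.
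\]
Hence the right side of \eqref{betalow} is at least $1+2z-z^2/2$, which is positive because $z\le2/3$.
\end{proof}

Let $B=P^\perp V:N\to N^\perp$, so that $B^*=PV$ on $N^\perp$, and let $D=B^*L^{-1}B$. Let $P_\lambda$ be the spectral projections of $A$. For a symmetric operator $E$ on $N$ we define
\[
\bar E=\sum_\lambda P_\lambda EP_\lambda,\qquad E^\sharp=\sum_{\lambda\ne\lambda'}\frac{P_\lambda EP_{\lambda'}}{\lambda-\lambda'} .
\]

\begin{lemma}\label{diag}
The operator $E^\sharp$ is antisymmetric, and $AE^\sharp-E^\sharp A=E-\bar E$. If $E=B^*B$ or $E=D$, then $\bar E$ is positive definite.
\end{lemma}

\begin{proof}
The first sentence is immediate. If $A\chi=\lambda\chi$ and $B\chi=0$, then $V\chi=\lambda\chi$, and so $\chi=0$. Thus $B$ is injective on each eigenspace of $A$.
\end{proof}

Note that $\bar D=D_0$ on $\ker A$. We end with the facts that we need about the Burgers equation.

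\begin{lemma}\label{burg}
Let $u_0\in L^2\cap L^\infty(\R)$, and let $u$ be the entropy solution of $\p_\tau u+\frac\beta2\p_yu^2=0$ with datum $u_0$.
\begin{enumerate}
\item $u\in C([0,\infty);L^2)$, and $\|u(\tau)\|\to0$ as $\tau\to\infty$.
\item Let $\mathfrak m_{\tau,y}$ be a Young measure with uniformly bounded support. Suppose that
\[
\iint\big(\mathfrak m(\varphi)\,\p_\tau\rho+\beta\,\mathfrak m(\psi)\,\p_y\rho\big)\,dy\,d\tau+\int\varphi(u_0)\rho(0,y)\,dy\ge0
\]
for every convex $\varphi\in C^2$, with $\psi'(s)=s\varphi'(s)$, and every nonnegative $\rho\in C_c^1([0,\infty)\times\R)$. Then $\mathfrak m_{\tau,y}$ is the Dirac mass at $u(\tau,y)$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is DiPerna's theorem \cite{DiP}, in the form given in \cite{EGH}.

For (1), recall from \cite{Daf} that $u$ is bounded, is continuous into $L^1_{\rm loc}$, and satisfies Oleinik's inequality $\beta\p_yu\le1/\tau$. The inequality for the entropy $u^2$ outside a cone then gives continuity into $L^2$. Oleinik's inequality gives $\|u(\tau)\|_\infty^3\le3\|u_0\|^2/(\beta\tau)$. Since $\int(|u|-k)_+\,dy$ does not increase in time,
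\[
\|u(\tau)\|^2\le2\int_0^{\|u(\tau)\|_\infty}\!\int(|u_0|-k)_+\,dy\,dk\to0 .\qedhere
\]
\end{proof}

\section{Energy estimates}\label{energy}

In this section and the next we take the mean free path as the unit of length. Then $f=J+\sqrt J\,h$ solves
\begin{equation}\label{h}
h_t+Vh_x+Lh=\Gamma(h,h).
\end{equation}
We assume that the datum satisfies
\begin{equation}\label{small}
\|h_0\|_{H^2}\le\zeta,\qquad\|\p_xh_0\|_{H^1}\le\alpha\zeta,\qquad0<\zeta\le\alpha\le1,
\end{equation}
with $\zeta$ below a small absolute constant. The only bound on $V$ that we use is $|V|\le C\nu$.

Decompose $h=u+m(u)+G$, where $u=Ph$. Then $G\in N^\perp$, and Lemma \ref{equil} gives
\begin{align}
u_t+Au_x+B^*G_x&=-\p_xPVm(u),\label{u}\\
G_t+Bu_x+P^\perp VG_x+LG&=\mathcal N,\label{G}
\end{align}
where
\[
\mathcal N=2\Gamma(u+m,G)+\Gamma(G,G)-P^\perp V\p_xm-\p_tm .
\]
Since $u_t=-PVh_x$, we have $|u_t|\le C|h_x|$ and $|u_{xt}|\le C|h_{xx}|$. By Lemma \ref{tri},
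\begin{equation}\label{N}
|\mathcal N|_-\le C|h|\,\big(|G|_++|h_x|\big).
\end{equation}

\begin{lemma}\label{comp}
Suppose that $a(t,x)\in N$ and $b(t,x)\in N^\perp$ satisfy
\[
a_t+Aa_x+B^*b_x=S_1,\qquad b_t+Ba_x+P^\perp Vb_x+Lb=S_2 .
\]
Put $E=B^*B$ and $\mathcal I(a,b)=\int\big(\la b,Ba_x\ra+\la E^\sharp a,a_x\ra\big)dx$. Then
\[
\frac d{dt}\mathcal I+c\|a_x\|^2\le C\big(\|b\|_+^2+\|b_x\|_+^2+\|S_1\|^2+\|S_2\|_-^2\big).
\]
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\frac d{dt}\mathcal I=\int\big(\la b_t,Ba_x\ra-\la b_x,Ba_t\ra+2\la E^\sharp a_t,a_x\ra\big)dx .
\]
Insert the two equations. By Lemma \ref{diag}, the terms quadratic in $a_x$ add up to
\[
-\la(E+2E^\sharp A)a_x,a_x\ra=-\la\bar Ea_x,a_x\ra\le-c|a_x|^2 .
\]
Young's inequality handles the other terms.
\end{proof}

\begin{proposition}\label{global}
Under \eqref{small}, equation \eqref{h} has a unique global solution that lies in $\mathcal X([0,T])$ for every $T$. It satisfies
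\begin{align}
\sup_t\|h\|_{H^2}^2+\int_0^\infty\big(\|G\|_+^2+\|h_x\|_+^2\big)dt&\le C\zeta^2,\label{E0}\\
\sup_t\|h_x\|_{H^1}^2+\int_0^\infty\big(\|G_x\|_+^2+\|h_{xx}\|_+^2\big)dt&\le C\alpha^2\zeta^2.\label{E1}
\end{align}
If $\sqrt J+h_0\ge0$, then $\sqrt J+h\ge0$.
\end{proposition}

\begin{proof}
\emph{Local solutions.} For each frequency $\xi$, the form of $L+i\xi V$ is bounded on $\cH_+$. Its real part is at least $c|\cdot|_+^2-C|\cdot|^2$, uniformly in $\xi$. So, for intervals $I$ of length at most one, the linear problem with source $S$ has a unique solution, and
\[
\|h\|_{\mathcal X(I)}\le C\big(\|h_0\|_{H^2}+\|S\|_{L^2(I;H^2_x\cH_-)}\big).
\]
Lemma \ref{tri} gives $\|\Gamma(h,k)\|_{L^2(I;H^2_x\cH_-)}\le C\|h\|_{\mathcal X}\|k\|_{\mathcal X}$. The contraction principle then gives a solution on $[0,1]$ for small data.

If $h+k$ is another solution, then $\|k\|_{\mathcal X}\le C(\|h\|_{\mathcal X}+\|k\|_{\mathcal X})\|k\|_{\mathcal X}$ on intervals that start where $k=0$. On short intervals this forces $k=0$, which proves uniqueness.

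\emph{Derivatives.} Assume that $\|h\|_{H^2}$ is small, and put
\[
\cD_1=\|P^\perp h_x\|_+^2+\|h_{xx}\|_+^2,\qquad\cD=\|G\|_+^2+\|u_x\|^2+\cD_1 .
\]
Since $G_x=P^\perp h_x-m'(u)u_x$,
\begin{equation}\label{Gx}
\|G_x\|_+^2\le C\cD_1+C\|h\|_{H^2}^2\cD .
\end{equation}
In particular $\sup_x|G|_+\le C\cD^{1/2}$. Using $|h|_+\le C|h|+|G|_+$ in Lemma \ref{tri}, we find
\[
\|\p_x\Gamma(h,h)\|_-+\|\p_x^2\Gamma(h,h)\|_-\le C\|h\|_{H^2}\cD^{1/2}.
\]
Differentiate \eqref{h} once and twice, and test with $h_x$ and $h_{xx}$. Use \eqref{coercive} and $P\Gamma=0$. Then add a small multiple $\rho_1$ of the inequality of Lemma \ref{comp} for $(a,b)=(u_x,P^\perp h_x)$. The functional
\[
\mathcal E_1=\|h_x\|_{H^1}^2+\rho_1\,\mathcal I(u_x,P^\perp h_x)
\]
is equivalent to $\|h_x\|_{H^1}^2$, and
\begin{equation}\label{dE1}
\frac d{dt}\mathcal E_1+c\,\cD_1\le C\|h\|_{H^2}^2\cD .
\end{equation}

\emph{Order zero.} Test \eqref{u} with $\nabla\eta(u)$. The flux terms combine to $\p_xq(u)$, and so
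\[
\frac d{dt}\int\eta(u)\,dx=\int\la\nabla^2\eta(u)u_x,B^*G\ra\,dx=\int\big(\la Bu_x,G\ra+O(|u||u_x||G|)\big)\,dx .
\]
When we test \eqref{G} with $G$, the term $\la Bu_x,G\ra$ appears with the opposite sign. By \eqref{N},
\[
\frac d{dt}\Big(\int\eta(u)\,dx+\frac12\|G\|^2\Big)+c\|G\|_+^2\le C\|h\|_{H^2}\cD .
\]
Add \eqref{dE1} and a small multiple of the inequality of Lemma \ref{comp} for $(u,G)$. In view of \eqref{Gx}, we obtain a functional $\mathcal E$, equivalent to $\|h\|_{H^2}^2$, with
\[
\frac d{dt}\mathcal E+c\,\cD\le C\mathcal E^{1/2}\cD .
\]
For small $\zeta$, a continuity argument gives global existence, \eqref{E0}, and $\int_0^\infty\cD\,dt\le C\zeta^2$. Then \eqref{dE1}, \eqref{Gx} and $\zeta\le\alpha$ give \eqref{E1}.

\emph{Sign.} The function $F=\sqrt J+h$ solves $F_t+VF_x+\nu_FF=\Gamma^+(F,F)$, where $\nu_F\ge\nu_J-C\nu|h|\ge c\nu$. Let $k=\max(-F,0)$. Since $\max(F,0)\le\sqrt J+\sqrt{h^2}$ pointwise,
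\[
\Gamma^+(F,F)\ge-2\Gamma^+(k,\sqrt J)-2\Gamma^+\big(k,\sqrt{h^2}\big).
\]
Test the equation with $-k$. Lemmas \ref{gap} and \ref{tri} give
\[
\frac d{dt}\|k\|^2\le C\big(1+\sup_x|h|_+^2\big)\|k\|^2 .
\]
The coefficient is locally integrable in time. Hence $k=0$ if $k(0)=0$.
\end{proof}

\section{Interaction estimates for the waves}\label{waves}

We keep the assumptions \eqref{small}. Norms with subscript $t,x$ are taken over $(0,\infty)\times\R$ unless another time interval is specified.

Complete $\chi_\pm$ to an orthonormal basis $\chi_j=\sqrt J\phi_j$ of $N$, with $j\in\{+,-,1,2,3\}$, such that
\[
A\chi_j=\lambda_j\chi_j,\qquad\bar D\chi_j=d_j\chi_j .
\]
Thus $\lambda_\pm=\pm c_s$, the other three speeds vanish, and every $d_j$ is positive. Put $\beta_\pm=\pm\beta$ and $\beta_1=\beta_2=\beta_3=0$. The unknowns that diagonalize the viscosity are
\[
w=u-D^\sharp u_x,\qquad w_j=\la w,\chi_j\ra .
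\]
We have $w\in C_tH^1_x\cap C^1_tL^2_x$, which justifies the chain rules below. By Proposition \ref{global},
\begin{equation}\label{w}
\sup_t\|w\|_{H^1}+\|w_x\|_{L^2_{t,x}}\le C\zeta,\qquad\sup_t\|w-u\|\le C\alpha\zeta .
\end{equation}

\begin{proposition}\label{reduce}
We have
\begin{equation}\label{hw}
\sup_t\|h-w-e^{-tL}P^\perp h_0\|\le C\alpha\zeta ,
\end{equation}
and
\begin{equation}\label{wj}
\p_tw_j+\lambda_j\p_xw_j+\frac{\beta_j}2\p_xw_j^2=\p_x\big(d_j\p_xw_j+R_j+Z_j\big)+S_j .
\end{equation}
Here $Z_j$ is a linear combination of the products $w_kw_l$ with $\lambda_k=\lambda_l\ne\lambda_j$. The term $R_j$ is the sum of a function $R_j^0$ and a linear combination of the products $w_kw_l$ with $\lambda_k\ne\lambda_l$. Finally,
\begin{equation}\label{RS}
\|R_j^0\|_{L^2_{t,x}}+\|S_j\|_{L^1_tL^2_x}\le C\alpha\zeta .
\end{equation}
\end{proposition}

\begin{proof}
Let $G_0=G(0)$ and $W=G-e^{-tL}G_0+L^{-1}Bu_x$. By \eqref{G},
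\[
W_t+LW=\mathcal N-P^\perp VG_x+L^{-1}Bu_{xt},\qquad\|W(0)\|\le C\alpha\zeta .
\]
By \eqref{N}, \eqref{E0} and \eqref{E1}, the right side has norm at most $C\alpha\zeta$ in $L^2_{t,x}\cH_-$. Since $W\in N^\perp$, inequality \eqref{coercive} gives
\[
\sup_t\|W\|+\|W\|_{L^2_{t,x}\cH}\le C\alpha\zeta .
\]
Together with $\|m(u)\|\le C\zeta^2$, this proves \eqref{hw}.

Let $Y=u_t+Au_x$. Equations \eqref{u}, \eqref{E0} and \eqref{E1} give $\|Y\|_{L^2_{t,x}}\le C\alpha\zeta$. Substituting for $G$ in \eqref{u}, we get
\[
Y=Du_{xx}-\p_x\big(PVm(u)+B^*W\big)+S,\qquad S=-B^*e^{-tL}\p_xG_0 .
\]
Since $e^{-tL}$ decays exponentially on $N^\perp$, we have $\|S\|_{L^1_tL^2_x}\le C\alpha\zeta$. Lemma \ref{diag} gives
\[
w_t+Aw_x=Y-D^\sharp Y_x-(D-\bar D)u_{xx}.
\]
With $\mathcal B(w)=PVP^\perp(w^2/\sqrt J)$, it follows that
\[
w_t+Aw_x+\tfrac12\p_x\mathcal B(w)=\p_x(\bar Dw_x+R^0)+S,
\]
where
\[
R^0=\bar DD^\sharp u_{xx}-B^*W-D^\sharp Y+\big(\tfrac12\mathcal B(w)-PVm(u)\big).
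\]
The first three terms of $R^0$ are $O(\alpha\zeta)$ in $L^2_{t,x}$. The bracket is bounded pointwise by $C|u|^3+C(|u|+|u_x|)|u_x|$. Since $\int|u|^6dx\le C\|u\|^4\|u_x\|^2$, its $L^2_{t,x}$ norm is at most $C\zeta^2$. This proves \eqref{RS}.

Finally, $P^\perp V\chi_j=(V-\lambda_j)\chi_j$, and so
\[
\la\mathcal B(w),\chi_j\ra=\sum_{k,l}w_kw_l\int(\hat v_1-\lambda_j)\phi_j\phi_k\phi_lJ\,dv .
\]
The terms with $\lambda_k=\lambda_l=\lambda_j$ add up to $\beta_jw_j^2$. For $j=\pm$ this follows from \eqref{coef} and the reflection $v_1\to-v_1$. For the other $j$ the integrands are odd in $v_1$, by Lemma \ref{sound}. The remaining terms go into $Z_j$ and $R_j$.
\end{proof}

We say that $b\in C([0,T];H^1(\R))$ is a \emph{wave of speed $\lambda$ and size $M$} if
\[
\p_t(b^2)+\p_x(\lambda b^2+\mu b^3+b\,r)=s
\]
in distributions, where $\mu$ is a constant with $|\mu|\,\|b\|_\infty\le c_s/4$, and, on $[0,T]\times\R$,
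\[
\sup_t\|b\|_{H^1}^2+\|r\|_{L^2_{t,x}}^2+\|s\|_{L^1_{t,x}}\le M^2 .
\]

\begin{lemma}\label{inter}
Let $b$ and $\tilde b$ be waves of speeds $\lambda,\tilde\lambda$ and sizes $M,\tilde M$. If $|\lambda-\tilde\lambda|\ge c_s$, then
\[
\|b\tilde b\|_{L^2([0,T]\times\R)}\le CM\tilde M,
\]
with $C$ independent of $T$.
\end{lemma}

\begin{proof}
We may assume that $\lambda>\tilde\lambda$. Let
\[
\mathcal G(t)=\iint_{x<y}b(t,x)^2\,\tilde b(t,y)^2\,dx\,dy,\qquad0\le\mathcal G\le M^2\tilde M^2 .
\]
The following computation is justified by mollifying the two balance laws in $x$:
\begin{align*}
\mathcal G'={}&-\int(\lambda-\tilde\lambda+\mu b-\tilde\mu\tilde b)\,b^2\tilde b^2\,dx-\int b\tilde b\,(r\tilde b-\tilde rb)\,dx\\
&+\iint_{x<y}\big(s(x)\tilde b(y)^2+b(x)^2\tilde s(y)\big)\,dx\,dy .
\end{align*}
Integrate over $[0,T]$, and use $\|b\|_\infty\le M$ and $\|\tilde b\|_\infty\le\tilde M$. The finite quantity $I=\|b\tilde b\|_{L^2}^2$ then satisfies
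\[
\tfrac12c_sI\le3M^2\tilde M^2+2M\tilde M\sqrt I .\qedhere
\]
\end{proof}

\begin{proposition}\label{null}
If $\lambda_j\ne\lambda_k$, then $\|w_jw_k\|_{L^2_{t,x}}\le C\zeta^2$. For every $j$,
\begin{equation}\label{RZ}
\|R_j\|_{L^2_{t,x}}\le C\alpha\zeta,\qquad\|w_j\p_xZ_j\|_{L^1_{t,x}}\le C\zeta^3 .
\end{equation}
Moreover, if $b_t+\lambda_jb_x=d\,b_{xx}$ with $0\le d\le d_j$, and if $\lambda_k\ne\lambda_j$, then
\begin{equation}\label{bw}
\|b\,w_k\|_{L^2_{t,x}}\le C\zeta\,\|b(0)\|_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $I(T)=\sum_{\lambda_k\ne\lambda_l}\|w_kw_l\|^2_{L^2([0,T]\times\R)}$. The structure of $Z_j$ gives
\begin{equation}\label{Zx}
|\p_xZ_j|\le C|w_x|\sum_{\lambda_k\ne\lambda_j}|w_k| .
\end{equation}
On $[0,T]$, we therefore obtain from \eqref{w} and \eqref{RS} that
\begin{equation}\label{RZI}
\|R_j\|_{L^2_{t,x}}\le C\big(\alpha\zeta+\sqrt{I(T)}\big),\qquad\|w_j\p_xZ_j\|_{L^1_{t,x}}\le C\zeta\sqrt{I(T)} .
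\end{equation}
Multiply \eqref{wj} by $2w_j$. This shows that $w_j$ is a wave of speed $\lambda_j$, with
\[
\mu=\tfrac23\beta_j,\qquad r=-2(d_j\p_xw_j+R_j),\qquad s=r\,\p_xw_j+2w_j(\p_xZ_j+S_j).
\]
By \eqref{w}, \eqref{RS} and \eqref{RZI}, we may take its size to satisfy $M^2\le C(\zeta^2+I(T))$. Lemma \ref{inter} now gives
\[
I(T)\le C\big(\zeta^2+I(T)\big)^2 .
\]
Since $I$ is continuous, $I(0)=0$, and $\zeta$ is small, $I(T)\le C\zeta^4$ for all $T$. This proves the first claim and \eqref{RZ}.

It also shows that each $w_k$ is a wave of size $C\zeta$ on every time interval. The function $b$ is a wave of size $C\|b(0)\|_{H^1}$, with $\mu=0$, $r=-2db_x$ and $s=-2db_x^2$. So \eqref{bw} follows from Lemma \ref{inter}.
\end{proof}

\section{Convergence to the entropy solution}\label{limit}

\begin{proof}[Proof of Theorem \ref{main}]
Constants may now depend on the sequence of data, but not on $\eps$ or $\delta$.

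\emph{Step 1: scaling.} Put $h(t,x)=\delta\,\Phi^\eps(\eps t,\eps x)$. Then \eqref{BE} becomes \eqref{h}, and
\[
\|\p_x^ih_0\|=\frac{\delta}{\sqrt\eps}\,\eps^i\|\p_x^i\Phi_0^\eps\| .
\]
By \eqref{regime} and \eqref{data}, condition \eqref{small} holds with $\zeta=C_0\delta/\sqrt\eps$, for a fixed $C_0$, and with $\alpha\to0$. Proposition \ref{global} gives existence, uniqueness and nonnegativity.

An error $o(\zeta)$ in $\|h\|$ is an error $o(1)$ in $\|\Phi^\eps\|$. By \eqref{hw}, it remains to identify the five functions $w_j$ up to $o(\zeta)$, uniformly in time.

\emph{Step 2: the heat and shear modes.} Let $j\in\{1,2,3\}$ and $b=e^{td_j\p_x^2}\la h_0,\chi_j\ra$. The difference $e=w_j-b$ solves
\[
e_t-d_je_{xx}=\p_xR_j+\p_xZ_j+S_j,\qquad\|e(0)\|\le C\alpha\zeta .
\]
By \eqref{RZ}, \eqref{bw} and \eqref{Zx}, we have $\|e\,\p_xZ_j\|_{L^1_{t,x}}\le C\zeta^3$. The energy inequality gives
\[
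\sup_t\|e\|^2\le C(\alpha^2\zeta^2+\zeta^3)=o(\zeta^2).
\]
After rescaling, the three functions $b\chi_j$ add up to $e^{\eps tD_0\p_x^2}P_0\Phi_0^\eps$. This accounts for the corresponding term in \eqref{conv}.

\emph{Step 3: entropy inequalities for a sound wave.} We treat $j=+$; the case $j=-$ is the same. Define
\[
U(\tau,y)=\delta^{-1}w_+(t,x),\qquad\tau=\eps\delta t,\qquad y=\eps(x-c_st),
\]
so that $d\tau\,dy=\eps^2\delta\,dt\,dx$. By \eqref{w}, $U$ is bounded in $L^\infty_\tau L^2_y$, and $U(0)\to u_+(0)$ in $L^2$. We must show that
\begin{equation}\label{goal}
\sup_{\tau\ge0}\|U(\tau)-u_+(\tau)\|\to0 .
\end{equation}

Equation \eqref{wj} becomes
\begin{equation}\label{U}
\p_\tau U+\frac\beta2\p_yU^2=\p_y(\mathcal J+\mathcal Z)+\Sigma,
\end{equation}
where
\[
\mathcal J=\frac{d_+\p_xw_++R_+}{\delta^2},\qquad\mathcal Z=\frac{Z_+}{\delta^2},\qquad\Sigma=\frac{S_+}{\eps\delta^2}.
\]
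From \eqref{w}, \eqref{RS} and \eqref{RZ} we get
\begin{equation}\label{J}
\|\mathcal J\|_{L^2_{\tau,y}}^2\le C\eps/\delta\to0,\qquad\|\Sigma\|_{L^1_\tau L^2_y}\le C\alpha\to0 .
\end{equation}
For $\rho\in C_c^\infty(\R)$, apply \eqref{bw} with $d=0$ and $b=\rho(\eps(x-c_st))$. Since $\|b(0)\|_{H^1}^2\le C_\rho/\eps$,
\begin{equation}\label{Z}
\iint\rho(y)^2|\mathcal Z|\,d\tau\,dy\le C_\rho\,\frac{\eps^2}{\delta}\cdot\frac{\zeta^2}\eps\le C_\rho\,\delta\to0 .
\end{equation}

Call $\varphi\in C^2(\R)$ \emph{normalized} if $\varphi(0)=\varphi'(0)=0$ and $0\le\varphi''\le1$. For such $\varphi$ let $\psi(s)=\int_0^s\xi\varphi'(\xi)\,d\xi$. Multiply \eqref{U} by $\varphi'(U)$, and use
\[
|\varphi'(U)|\le|U|,\qquad-\p_yU\,\mathcal J\le\frac{R_+^2}{4d_+\eps\delta^3}.
\]
We obtain
\begin{equation}\label{kruz}
\p_\tau\varphi(U)+\beta\,\p_y\psi(U)\le\p_y\big(\varphi'(U)\mathcal J\big)+\mathcal M,
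\end{equation}
where
\[
\mathcal M=\frac1{\eps\delta^3}\Big(\frac{R_+^2}{4d_+}+|w_+\p_xZ_+|+|w_+S_+|\Big).
\]
By \eqref{w}, \eqref{RS} and \eqref{RZ},
\begin{equation}\label{M}
\|\mathcal M\|_{L^1_{\tau,y}}\le C\frac\eps{\delta^2}\big(\alpha^2\zeta^2+\zeta^3+\alpha\zeta^2\big)\le C\alpha\to0 .
\end{equation}
In particular,
\begin{equation}\label{mono}
\int\varphi(U(\tau_2))\,dy\le\int\varphi(U(\tau_1))\,dy+C\alpha\qquad(0\le\tau_1\le\tau_2),
\end{equation}
with $C$ independent of $\varphi$, $\tau_1$ and $\tau_2$.

\emph{Step 4: identification of the limit.} Let $K=\|u_+(0)\|_\infty$, and let $\bar U$ be the truncation of $U$ to $[-K,K]$. By approximation, \eqref{mono} holds for $\varphi(s)=\frac12(|s|-K)_+^2$. Hence
\begin{equation}\label{trunc}
\sup_\tau\|U-\bar U\|\to0 .
\end{equation}

Let $\mathfrak m$ be the Young measure of a subsequence of $\bar U$. If $\varphi$ is normalized and $\varphi''$ has compact support, then $|\psi'(s)|\le C|s|$. So \eqref{J}, \eqref{M} and \eqref{trunc} allow us to pass to the limit in \eqref{kruz}, tested against a nonnegative function in $C_c^1([0,\infty)\times\R)$. This gives the inequality of Lemma \ref{burg}(2) for such $\varphi$. By \eqref{U}, \eqref{J}, \eqref{Z} and \eqref{trunc}, it holds with equality for affine $\varphi$.

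On $[-K,K]$, every convex $C^2$ function is the sum of an affine function and a positive multiple of one of these normalized functions. Lemma \ref{burg}(2) therefore applies. Since the limit is unique, the whole sequence $U$ converges to $u_+$ in $L^2_{\rm loc}$.

Next choose a normalized $\varphi$ that equals $s^2/2$ on $[-K,K]$ and has compactly supported $\varphi''$. Test \eqref{kruz} with $\rho(y/R)$, where $0\le\rho\le1$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. This gives
\[
\limsup_{\eps\to0}\sup_{\tau\le T}\int_{|y|\ge2R}\bar U^2\,dy\le\int_{|y|\ge R}u_+(0,y)^2\,dy+\frac{CT}R .
\]
Consequently
\begin{equation}\label{L2}
U\to u_+\quad\text{in }L^2((0,T)\times\R)\text{ for every }T .
\end{equation}

\emph{Step 5: uniformity in time.} Take any times $\tau_\eps\ge0$. Along a subsequence, $\tau_\eps\to\tau_*\in[0,\infty]$. Apply \eqref{mono} with $\varphi=s^2/2$ and $\tau_2=\tau_\eps$. If $\tau_*=0$, take $\tau_1=0$. Otherwise, average over $\tau_1$ in a compact subinterval of $(0,\tau_*)$, and then move this interval to $\tau_*$. By \eqref{L2} and Lemma \ref{burg}(1),
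\begin{equation}\label{limsup}
\limsup\|U(\tau_\eps)\|\le\|u_+(\tau_*)\|,
\end{equation}
where the right side is $0$ if $\tau_*=\infty$. In that case both $U(\tau_\eps)$ and $u_+(\tau_\eps)$ tend to $0$ in $L^2$.

Suppose that $\tau_*<\infty$. For $\rho\in C_c^\infty(\R)$, equations \eqref{U}--\eqref{Z} give
\[
\Big|\int\big(U(\tau_2)-U(\tau_1)\big)\rho\,dy\Big|\le C_\rho|\tau_2-\tau_1|+o(1),
\]
uniformly on bounded time intervals. With \eqref{L2}, this shows that $U(\tau_\eps)$ converges weakly to $u_+(\tau_*)$. By \eqref{limsup}, the convergence is strong.

In both cases $\|U(\tau_\eps)-u_+(\tau_\eps)\|\to0$. This proves \eqref{goal}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
Take $t=\tau/\delta$. Since $\eps t\to0$ and $t/\eps\to\infty$, \eqref{conv} gives
\[
\Phi^\eps(t)=\sum_\pm u_\pm(\tau,x\mp c_st)\chi_\pm+P_0\Phi_0+o(1)\quad\text{in }L^2 .
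\]
The three terms are orthogonal. So it suffices to prove that $\delta^{-2}H(f^\eps(t)|J)-\frac12\|\Phi^\eps(t)\|^2\to0$.

We have $H(f^\eps|J)=\iint J\,\Psi(\delta\Phi^\eps/\sqrt J)$, where $\Psi(z)=(1+z)\log(1+z)-z$. For $z\ge-1$ we have $0\le\Psi(z)\le z^2$, and $\Psi(z)=z^2/2+O(|z|^3)$.

Fix $\rho>0$. The set where $\delta|\Phi^\eps|>\rho\sqrt J$ has measure $O(\delta^2)$ with respect to $J\,dv\,dx$. The three terms above are translates in $x$ of fixed $L^2$ functions. Hence the integral of $(\Phi^\eps)^2$ over this set tends to zero. On the complement, the relative error in replacing $\Psi(z)$ by $z^2/2$ is $O(\rho)$. Letting $\rho\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{newton}]
Sections \ref{energy}--\ref{limit} use the collision operator only through Lemmas \ref{gap}--\ref{diag} and the bound $|V|\le C\nu$. That bound holds for hard spheres. Lemma \ref{gap} is Hilbert's classical result on the linearized hard-sphere operator \cite[Chapter 7]{CIP}.

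For Lemma \ref{tri}, the Cauchy--Schwarz inequality bounds the gain term by
\[
\Big(\int k^2l_*^2\,d\Lambda\Big)^{1/2}\Big(\int J'_*n'^2\,d\Lambda\Big)^{1/2},
\]
and $|v-v_*|\le\nu+\nu_*$. The loss terms are treated as before. Lemmas \ref{equil} and \ref{diag} hold with the same proofs.

In Lemma \ref{sound} we take $\varpi=|v|^2/3$, $\xi=c_sv_1$ and $\gamma=c_s^2=5/3$. The parity argument is unchanged. The Gaussian moments are
\[
\E[v_1(\varpi+\xi)^3]=\tfrac{50}3c_s,\qquad\E[(\varpi+\xi)^3]=\tfrac{110}9,
\]
and they give $\beta=2\sqrt2/3$.
\end{proof}

\end{document}
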